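\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BN}{\mathbb N}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CM}{\mathcal M}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CT}{\mathcal T}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\bb}{\mathbf b}
\newcommand{\bh}{\mathbf h}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Nm}{\operatorname{N}}
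\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}

\title[Singular intersections of two quadrics]{Rational points on singular intersections of two quadrics in six or more variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\BP^{m-1}$ be an intersection of two quadrics over $\BQ$ whose singular locus is a pair of conjugate points not joined by a line of $X$. We prove the Hardy--Littlewood asymptotic formula, and hence Manin's conjecture, for all such $X$ with $m\geqslant7$, and for $m=6$ when a certain discriminant is not a square. Earlier results for this family required $m\geqslant9$. The proof uses Kneser's neighbouring lattices and two logarithmic savings that go back to Hooley.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F_1,F_2$ be fixed integral quadratic forms in $m$ variables, and let $X\subset\BP^{m-1}$ be the variety $F_1=F_2=0$. To a weight $W\in C_c^\infty(\BR^m)$ we attach the counting function
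\begin{equation}\label{eq:count}
N_W(B):=\sum_{\substack{\bx\in\BZ^m\\F_1(\bx)=F_2(\bx)=0}}W\left(\frac{\bx}{B}\right).
\end{equation}
The Hardy--Littlewood heuristic predicts that $N_W(B)$ grows like $B^{m-4}$ times a product of local densities. For smooth $X$, the range given by Birch's theorem \cite{Birch} was extended to $m\geqslant11$ by Munshi \cite{Munshi} and to $m\geqslant10$ by Li--Rydin Myerson--Vishe \cite{LMV}, who also reach $m=9$ under the generalised Lindel\"of hypothesis. Square-root cancellation in the underlying exponential sums gives only $B^{m/2}$, so the range $m\leqslant8$ is past the classical limit of the circle method.

We study the varieties that satisfy the following condition.
\begin{enumerate}
\item[(H)] The singular locus of $X$ consists of two points, conjugate over a quadratic field $K$, and the line through them is not contained in $X$.
\end{enumerate}
Intersections of quadrics with a pair of conjugate singular points are central to the work of Colliot-Th\'el\`ene--Sansuc--Swinnerton-Dyer \cite{CTSSD} on the Hasse principle. Their quantitative study was begun by Browning--Munshi \cite{BM}, who obtained an asymptotic formula, for suitable weights, when $m\geqslant9$ and $K=\BQ(i)$. Arala \cite{Arala} treated imaginary quadratic fields $K$ when $m\geqslant10$. To our knowledge these are the best results for the family (H).

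This article settles the counting problem for every quadratic field $K$, and in every dimension $\dim X\geqslant3$, whenever the singular series converges.

\subsection{Main results on the growth of rational points}

Under (H), the pencil spanned by $F_1,F_2$ contains a rational form $Q$ of rank $m-2$ which is singular at the two singular points of $X$ (see \S\ref{se:normal}). It is unique up to a scalar, and we regard it as a non-degenerate form in $m-2$ variables. We assume that
\begin{equation}\label{eq:range}
m\geqslant7,\qquad\text{or}\qquad m=6\ \text{ and }\ \det Q\neq\square.
\end{equation}

For a place $v$ of $\BQ$, let $\sigma_v$ be the measure defined by the Leray form $d\bx/dF_1\,dF_2$ on the smooth $\BQ_v$-points of the affine cone over $X$. The \emph{singular integral} and the \emph{singular series} are
$$\mathfrak J(W):=\int W\,d\sigma_\infty,\qquad\mathfrak S:=\lim_{P\to\infty}\prod_{p\leqslant P}\sigma_p(\BZ_p^m).$$
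We check in \S\ref{se:normal} that both converge, and that $\mathfrak S>0$ if $X$ has a smooth point over every $\BQ_p$.

\begin{theorem}\label{thm:main}
Assume \textup{(H)} and \eqref{eq:range}. For every $W\in C_c^\infty(\BR^m)$ we have, as $B\to\infty$,
$$N_W(B)=\mathfrak S\,\mathfrak J(W)B^{m-4}+o(B^{m-4}).$$
\end{theorem}

Given a norm $\|\cdot\|$ on $\BR^m$, define the height of a point of $\BP^{m-1}(\BQ)$ to be the norm of a primitive integral representative.

\begin{theorem}\label{thm:manin}
Assume \textup{(H)} and \eqref{eq:range}. The number of points of $X(\BQ)$ of height at most $B$ is
$$\frac{\mathfrak S\,\sigma_\infty(\{\|\bx\|\leqslant1\})}{2\zeta(m-4)}B^{m-4}+o(B^{m-4}).$$
\end{theorem}

The anticanonical sheaf of $X$ is $\CO(m-4)$. Thus Theorem \ref{thm:manin} gives the growth conjectured by Manin \cite{FMT}, with a product of local densities as leading constant, as predicted by Peyre \cite{Peyre}. No thin set has to be removed. Condition \eqref{eq:range} cannot be dropped for $m=6$: if $\det Q$ is a square, the factors of $\mathfrak S$ are $1+p^{-1}+O(p^{-3/2})$.

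\subsection{Method of proof and earlier ideas}

In suitable coordinates $X$ is given by $\Nm_{K/\BQ}(\alpha)=R(x)$ and $Q(x)=0$, where $R$ is a second quadratic form in $n=m-2$ variables. Counting the $\alpha$ leads to a sum over the divisors of $R(x)\asymp B^2$. We therefore need the distribution of $R(x)$ modulo $q$, as $x$ runs over the zeros of $Q$ of size $B$, for $q$ as large as $B$.

The primitive zeros of $Q$ in one projective class modulo $q$ lie in a lattice of index $q^n$ on which $Q$ is divisible by $q^2$. Dividing this lattice by $q$ gives a neighbour of $\BZ^n$ in the sense of Kneser \cite{Kneser}. We are left to count zeros of size $B/q$ of a form whose determinant does not depend on $q$. Once the skew neighbours are controlled, this gives level of distribution $B(\log B)^{-\eps}$ for every $\eps>0$. The lifting from $p$ to $p^2$ is familiar from Heath-Brown's upper bounds for conics \cite{HB2}, and the plan of summing over lattices and sorting them by their shortest vector is that of Daniel \cite{Daniel} for binary forms.

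This level is just short of what is needed, and two logarithmic savings complete the argument. The first disposes of the divisors close to $B$. It is due to Hooley \cite{Hooley57,Hooley79}, and we use it in the form developed by de la Bret\`eche--Tenenbaum \cite{BT1,BT2} for Ch\^atelet surfaces. The second disposes of the non-trivial characters of the norm-one torus of $K$. As in Hooley's work on roots of polynomial congruences \cite{Hooley64}, the associated Weyl sums are small on average \emph{in absolute value}, so an upper bound sieve is enough to treat them. Woo \cite{Woo} used a saving of this kind for Ch\^atelet surfaces. Unlike \cite{BM}, we do not obtain a power saving in the error term.

\subsection{Outline}

In \S\ref{se:tools} we put $X$ in normal form and prove the estimates that we need for the zeros of a single quadratic form. In \S\ref{se:counting} we introduce the neighbouring lattices and treat in turn the small divisors, the middle divisors and the Hecke characters. Theorems \ref{thm:main} and \ref{thm:manin} are deduced in \S\ref{se:end}.

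\subsection{Notation}

Implied constants may depend on $F_1,F_2$, on $\eps>0$, and on any weights and sets of primes that have been fixed. The letter $C$ denotes a large constant which may change from line to line. We write $q\sim D$ for $D<q\leqslant2D$, and $\e(t)=\exp(2\pi it)$. Products over primes are taken in increasing order. The functions $\mu,\tau,\omega,\varphi$ have their usual meaning, and
$$\theta(a):=\prod_{p\mid a}(1+p^{-1/2}),\qquad\text{so that}\qquad\sum_{a\leqslant T}\theta(a)^C\ll T.$$
Let $\chi$ be the quadratic character of $K$ and $\Nm=\Nm_{K/\BQ}$. Then $r=1*\chi$ counts the ideals of a given norm. Arithmetic functions of $R(x)$ are evaluated at $|R(x)|$. The Euclidean norm is $|\cdot|$, and $\lambda_i(\Gamma)$ are the successive minima of a lattice $\Gamma$. We fix a smooth function $\varpi:\BR\to[0,1]$ which is $0$ on $[-1,1]$ and $1$ outside $[-2,2]$.

\section{Zeros of a single quadratic form}\label{se:tools}

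\subsection{Normal form and local densities}\label{se:normal}

Let $l$ be the line through the two singular points. The restrictions of $F_1,F_2$ to $l$ are proportional and not both zero. Hence a unique member $Q$ of the pencil vanishes on $l$, and it is rational. A member that is singular at one of the two points vanishes on $l$, so $Q$ is singular along $l$. Any other rational member is non-degenerate on $l$, and we may split off its restriction to $l$.

After rational changes of the variables and of the equations, we are therefore counting the solutions of
\begin{equation}\label{eq:normal}
\Nm(\alpha)=R(x),\qquad Q(x)=0,\qquad(\alpha,x)\in\CM.
\end{equation}
Here $n=m-2$, the forms $Q,R$ are integral, and $\CM$ has finite index in $\CO_K\times\BZ^n$. By the product formula these changes preserve $\mathfrak S\,\mathfrak J(W)$. As $X$ has no further singular point, the varieties
$$\CQ:=(Q=0)\subset\BP^{n-1},\qquad V:=(Q=R=0)\subset\BP^{n-1}$$
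are smooth. Put $\langle x,y\rangle:=Q(x+y)-Q(x)-Q(y)$. Let $S_0$ be a large finite set of primes containing $2$, the primes ramified in $K$, the primes dividing the index of $\CM$, and the primes of bad reduction of $\CQ$ and $V$.

Let $\nu_v$ be the Leray measure $dx/dQ$ on the non-zero $\BQ_v$-zeros of $Q$. It is homogeneous of degree $n-2$. Let $\nu_p^*$ be the measure of the set of primitive zeros in $\BZ_p^n$, and let $\rho(p^j)$ be the proportion of them with $p^j\mid R(x)$. We extend $\rho$ multiplicatively. For $p\notin S_0$ and $j\geqslant1$, Hensel's lemma and the Lang--Weil estimate give
\begin{equation}\label{eq:rho}
\rho(p^j)=\frac{\#V(\BZ/p^j\BZ)}{\#\CQ(\BZ/p^j\BZ)}=p^{-j}\bigl(1+O(p^{-1/2})\bigr),
\end{equation}
and we may assume $\rho(p)\leqslant\frac12$. For $q$ free of primes from $S_0$ we also have
\begin{equation}\label{eq:classes}
\#V(\BZ/q\BZ)\leqslant q^{n-3}\theta(q)^C,\qquad\#\CQ(\BZ/q\BZ)\geqslant q^{n-2}.
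\end{equation}
Since $V$ is smooth, at any fixed place the zeros with $|x|_v\asymp1$ and $|R(x)|_v\leqslant s$ have measure $O(s)$. In particular $\rho(a)\leqslant\theta(a)^C/a$ for all $a$.

The measure $\sigma_v$ is obtained by integrating the Leray measure of the conic $\Nm(\alpha)=R(x)$ against $\nu_v$. A bounded set meets this conic in measure $O(\log(2+|R(x)|_v^{-1}))$, so $\sigma_v$ is finite on bounded sets. For $p\notin S_0$ the integral points of the conic have measure $(1-\chi(p)/p)\,r(p^{v_p(R(x))})$. Hence the integral solutions with $x$ primitive have measure
\begin{equation}\label{eq:sigmastar}
\sigma_p^*:=\nu_p^*\left(1-\frac{\chi(p)}p\right)\sum_{j\geqslant0}\chi(p)^j\rho(p^j)=\nu_p^*\bigl(1+O(p^{-3/2})\bigr),
\end{equation}
and the other integral solutions have measure $O(p^{-2})$. Finally $\nu_p^*=1+O(p^{-2})$ for $n\geqslant5$, while $\nu_p^*=1+\bigl(\frac{\det Q}{p}\bigr)p^{-1}+O(p^{-2})$ for $n=4$. This proves the assertions about $\mathfrak S$ and $\mathfrak J$ made in the introduction.

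If $Q$ is anisotropic over $\BQ$, then some $\nu_v$ vanishes by the Hasse--Minkowski theorem, and our theorems are trivial. We assume from now on that $Q$ is isotropic.

\subsection{A uniform asymptotic formula}

For a lattice $\Gamma\subset\BQ^n$ put $\nu_f(\Gamma):=\prod_p\nu_p(\Gamma\otimes\BZ_p)$. Heath-Brown \cite[Theorems 5 and 6]{HB1} proved that, under \eqref{eq:range}, for fixed $\Gamma$ and fixed $w\in C_c^\infty(\BR^n\setminus\{0\})$,
\begin{equation}\label{eq:HB}
\sum_{y\in\Gamma,\ Q(y)=0}w(y/Y)=\bigl(\nu_\infty(w)\nu_f(\Gamma)+o(1)\bigr)Y^{n-2}\qquad(Y\to\infty).
\end{equation}
We need polynomial dependence on $\Gamma$ and $w$.

\begin{proposition}\label{prop:uniform}
There are constants $0<\delta<\frac12$ and $C$ with the following property. Let $H\geqslant2$. Suppose that $Q$ is integer-valued on $\Gamma$, that $\Gamma$ has covolume at most $H$, and that $\lambda_1(\Gamma)\geqslant H^{-1}$. Let $w\in C_c^\infty(\BR^n\setminus\{0\})$ be supported in $|y|\leqslant H$, with derivatives of order at most $n+3$ bounded by $H$. Then for all $Y>0$, uniformly in $\Gamma$ and $w$,
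$$\sum_{y\in\Gamma,\ Q(y)=0}w(y/Y)=\nu_\infty(w)\nu_f(\Gamma)Y^{n-2}+O(H^CY^{n-2-\delta}).$$
\end{proposition}

We shall use a standard consequence of the divisor bound. Let $G$ be a diagonal form in $d$ variables with non-zero integer coefficients of size at most $U$. If $d\geqslant3$, or if $d=2$ and $G$ is anisotropic, then uniformly in $\ell$,
\begin{equation}\label{eq:divisor}
\#\{\bb\in\BZ^d:|\bb|\leqslant U,\ G(\bb)=\ell\}\ll U^{d-2+\eps}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:uniform}]
It is enough to prove the formula for $Y\geqslant1$ with some leading constant of size $O(H^C)$ independent of $Y$. That constant is then identified by \eqref{eq:HB}. The case $Y<1$ follows because the sum is empty for $Y<H^{-2}$.

In a reduced basis of $\Gamma$, the form $Q$ has integer coefficients of size $O(H^C)$. It has a non-trivial zero of size $O(H^C)$, by Cassels' bound \cite{Cassels}. Split off a hyperbolic plane, diagonalise its complement and clear denominators. With $d=n-2$, our sum becomes
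$$\sum_{\substack{(a,c,\bb)\in\Gamma_1\\ac=G(\bb)}}w_1\left(\frac{(a,c,\bb)}Y\right),\qquad G(\bb)=g_1b_1^2+\dots+g_db_d^2,$$
where $\Gamma_1\subset\BZ^n$ is a lattice. Its index, the non-zero integers $g_i$, the radius of the support of $w_1$, and the derivatives of $w_1$ of order at most $n+3$ are all $O(H^C)$. If $d=2$, then $G$ is anisotropic by \eqref{eq:range}. Put $M:=4|g_1\cdots g_d|\,[\BZ^n:\Gamma_1]$.

Let $Y^{-1}\leqslant s\leqslant1$. By \eqref{eq:divisor}, inserting the factor $\varpi(a/sY)$ changes the sum by $O(H^CsY^{d+\eps})$. For $a\neq0$, let $\Omega_a$ be the set of $\bb\bmod aM$ with $a\mid G(\bb)$ and $(a,G(\bb)/a,\bb)\in\Gamma_1$. Poisson summation in $\bb$ gives
\begin{equation}\label{eq:poisson}
Y^d\sum_{a\neq0}\varpi\left(\frac a{sY}\right)\sum_{\bh\in\BZ^d}\gamma_a(\bh)\,J\left(\frac aY;\frac{Y\bh}{aM}\right),
\end{equation}
where
$$\gamma_a(\bh):=\frac1{|aM|^d}\sum_{\bb\in\Omega_a}\e\left(\frac{\bh\cdot\bb}{aM}\right),\qquad J(t;\mathbf k):=\int_{\BR^d}w_1\left(t,\frac{G(\bu)}t,\bu\right)\e(-\mathbf k\cdot\bu)\,d\bu.$$
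Only $sY\leqslant|a|\ll H^CY$ occur. For $\bh\neq0$, integration by parts shows that the factor $J$ in \eqref{eq:poisson} is $O((H/s)^C|\bh|^{-d-5})$.

For $a\in\BN$ define
\begin{align*}
\CT(a;\bh)&:=a^{1-d}\sum_{\substack{\bb\bmod a\\a\mid G(\bb)}}\e\left(\frac{\bh\cdot\bb}a\right)\\
&=\sum_{\substack{k\mid a\\(a/k)\mid\bh}}k^{-d}\sum_{\substack{t\bmod k\\(t,k)=1}}\ \sum_{\bb\bmod k}\e\left(\frac{tG(\bb)+(k\bh/a)\cdot\bb}k\right).
\end{align*}
The innermost Gauss sum has modulus at most $(Mk)^{d/2}$, so $\CT(a;0)\leqslant M^{d/2}\tau(a)$. Now suppose that $(a,M)=1$ and $\bh\neq0$. At most $|\bh|$ values of $k$ occur, and each satisfies $k\geqslant a/|\bh|$. The term indexed by $k$ is at most $k^{1-d/2}$ in modulus. When $d=2$, the sum over $t$ is a Ramanujan sum whose argument is non-zero, because $G$ is anisotropic, and is at most $M|\bh|^2$. The term is then at most $M|\bh|^2/k$. In all cases
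$$|\CT(a;\bh)|\leqslant M|\bh|^4a^{-1/2}.$$

Write $|a|=a_1a_2$ with $a_1\mid M^\infty$ and $(a_2,M)=1$. The Chinese remainder theorem gives
$$|a\gamma_a(\bh)|\leqslant\CT(a_1;0)\,|\CT(a_2;\bh)|,\qquad|a|\gamma_a(0)=\vartheta\,\CT(a_2;0),$$
where $0\leqslant\vartheta\leqslant\CT(a_1;0)$, and $\vartheta$ depends only on $a_1$, on $a_2\bmod M$ and on the sign of $a$. Since
\begin{equation}\label{eq:a1}
\sum_{a_1\mid M^\infty}\tau(a_1)a_1^{-1/2}\ll M^C,
\end{equation}
the terms with $\bh\neq0$ contribute $O((H/s)^CY^{d-1/2})$ to \eqref{eq:poisson}.

On integers prime to $M$ we have $\CT(\cdot\,;0)=1*f$. If $d\geqslant3$, then $|f(k)|\leqslant k^{-1/2}$. If $d=2$, then $f(k)=\chi_0(k)\varphi(k)/k$ with the non-principal character $\chi_0=\bigl(\frac{-g_1g_2}{\cdot}\bigr)$, so that $1*f$ is the convolution of $1*\chi_0$ with $\mu(k)\chi_0(k)/k$. In both cases the sum of $\CT(a_2;0)$ over $a_2\leqslant t$ in a reduced class modulo $M$ is a constant times $t$, plus $O(M^Ct^{1/2})$. For $d=2$ this follows from the hyperbola method. Summing over $a_1$ with \eqref{eq:a1}, we find
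$$\sum_{0<\pm a\leqslant t}|a|\gamma_a(0)=c_\pm t+O(H^Ct^{1/2}),\qquad c_\pm\ll H^C.$$
By partial summation, the terms with $\bh=0$ contribute
$$Y^d\int_\BR c_{\operatorname{sgn}t}\,\varpi(t/s)J(t;0)\frac{dt}{|t|}+O\bigl((H/s)^CY^{d-1/2}\bigr).$$
The integrand defining $J(t;0)$ vanishes unless $G(\bu)\ll H^C|t|$, so $J(t;0)\ll H^C|t|^{1/2}$. Removing $\varpi$ therefore costs $O(H^Cs^{1/2}Y^d)$. We conclude by taking $s$ to be a sufficiently small negative power of $Y$.
\end{proof}

A function on $(\BZ/q\BZ)^n$ that is invariant under multiplication by units is a linear combination of indicator functions of cyclic subgroups, by M\"obius inversion. If the function is bounded by $1$, the sum of the absolute values of the coefficients is at most $q^C$. Thus Proposition \ref{prop:uniform} also covers congruence conditions of this kind.

\subsection{Arithmetic functions along the quadric}

Let $\CZ$ be the set of primitive $x\in\BZ^n$ with $Q(x)=0$ and $R(x)\neq0$. The next bound is proved by the method of Shiu \cite{Shiu} and Nair--Tenenbaum \cite{NT}.

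\begin{proposition}\label{prop:sieve}
There is $\kappa>0$ with the following property. Let $F:\BN\to[0,\infty)$ satisfy $F(1)=1$ and $F(ab)\leqslant F(a)\tau(b)^A$ for coprime $a,b$. Then for $T\geqslant2$ and $s\geqslant T^{-\kappa}$,
$$\sum_{\substack{x\in\CZ,\ T/2\leqslant|x|\leqslant T\\|R(x)|\leqslant sT^2}}F(R(x))\ll_A\frac{sT^{n-2}}{\log T}\,\Sigma,\qquad\Sigma:=\sum_{a\leqslant T}\frac{F(a)\theta(a)^C}a.$$
\end{proposition}

\begin{proof}
We may assume $s\ll1$. Majorise the region by $w(x/T)$, where $w\geqslant0$ is smooth, $\nu_\infty(w)\ll s$, and the derivatives of $w$ of order $j$ are $O(s^{-j})$. By Proposition \ref{prop:uniform} and M\"obius inversion, the weighted number of primitive zeros with $q\mid R(x)$ is
$$\rho(q)\Xi+O\bigl((2q/s)^CT^{n-2-\delta}\bigr),\qquad\Xi\ll sT^{n-2}.$$
Put $z=T^\kappa$, with $\kappa$ small. For $a,y\leqslant z$, the upper bound sieve shows that the number of $x$ for which $a\mid R(x)$, and every prime $p<y$ dividing $R(x)$ divides $a$, is
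\begin{equation}\label{eq:sifted}
\ll\frac{sT^{n-2}\theta(a)^C}{a\log2y}.
\end{equation}

Order the prime powers that exactly divide $R(x)$ according to the size of the prime. Write $|R(x)|=ab$, where $a$ is the longest initial product not exceeding $z$, and let $p$ be the least prime factor of $b$.

If $b=1$ or $p>z^{1/2}$, then $\tau(b)\ll1$ and \eqref{eq:sifted} suffices.

If $p\leqslant z^{1/2}$ and $a\leqslant z^{1/2}$, then $R(x)$ is divisible by some $p^j\in(z^{1/2},z]$ with $j\geqslant2$. There are $O(sT^{n-2}z^{-1/4})$ such $x$, which suffices because $F(R(x))\ll T^\eps$.

In the remaining case $a>z^{1/2}$ and $z^{1/(u+1)}<p\leqslant z^{1/u}$ for an integer $2\leqslant u\ll\log T$. Then $\tau(b)^A\ll\min(C_A^u,T^\eps)$. By \eqref{eq:sifted}, each $u$ contributes
$$\ll\min(C_A^u,T^\eps)\frac{usT^{n-2}}{\log T}\,z^{-\beta/2}\sum_a\frac{F(a)\theta(a)^Ca^\beta}a$$
for any $\beta>0$, where $a\leqslant z$ has no prime factor above $z^{1/u}$. Take $\beta=\min(\frac13,K_0u/\log z)$, with $K_0$ large in terms of $A$. Expand $a^\beta=\prod_{p^j\|a}(1+(p^{j\beta}-1))$ and use the hypothesis on $F$. The sum over $a$ is then at most
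$$\Sigma\prod_{p\leqslant z^{1/u}}\Bigl(1+\theta(p)^C\sum_{j\geqslant1}\frac{(j+1)^A(p^{j\beta}-1)}{p^j}\Bigr)\ll_{A,K_0}\Sigma.$$
As $z^{-\beta/2}=\max(z^{-1/6},\exp(-K_0u/2))$, the sum over $u$ is acceptable.
\end{proof}

In particular, if $0\leqslant F\leqslant\tau^A$ is multiplicative and $\sum_{p\leqslant T}F(p)/p\leqslant\gamma\log\log T+O(1)$, then
\begin{equation}\label{eq:mult}
\sum_{x\in\CZ,\ |x|\leqslant T}F(R(x))\ll T^{n-2}(\log T)^{\gamma-1}.
\end{equation}
We shall also apply Proposition \ref{prop:sieve} to the functions
$$\Delta(a,f):=\sup_{u\in\BR,\ 0\leqslant v\leqslant1}\Bigl|\sum_{d\mid a,\ u<\log d\leqslant u+v}f(d)\Bigr|,\qquad\Delta(a):=\Delta(a,1).$$

\begin{lemma}[{\cite[Chapter 7]{HT} and \cite[Th\'eor\`eme 1.1]{BT1}}]\label{le:Delta}
For $T\geqslant2$, the non-principal real character $\chi$, and any $\eps>0$, we have
$$\sum_{a\leqslant T}\Delta(a)\ll T(\log T)^\eps,\qquad\sum_{a\leqslant T}\Delta(a,\chi)^2\ll T(\log T)^\eps.$$
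\end{lemma}

Given a finite set of primes $S$, let $a'$ denote the largest positive divisor of $a$ that is free of primes from $S$. Both $\Delta(a)\theta(a)^C$ and $\Delta(a',\chi)^2$ satisfy the hypothesis of Proposition \ref{prop:sieve}. Powers of $\theta$ are harmless, since for $F\leqslant\tau^2$ H\"older's inequality gives
$$\sum_{a\leqslant T}\frac{F(a)\theta(a)^C}a\leqslant\Bigl(\sum_{a\leqslant T}\frac{F(a)}a\Bigr)^{1-\eps}\Bigl(\sum_{a\leqslant T}\frac{\tau(a)^2\theta(a)^{C/\eps}}a\Bigr)^\eps.$$
Consequently
\begin{equation}\label{eq:DeltaZ}
\sum_{x\in\CZ,\ |x|\leqslant T}\Bigl(\Delta(R(x))\theta(R(x))^C+\Delta(R(x)',\chi)^2\Bigr)\ll T^{n-2}(\log(2+T))^\eps.
\end{equation}

\subsection{Upper bounds in skew lattices}

Let $\beta(\Gamma)$ be the number of points of a lattice $\Gamma$ in the closed unit ball. Then $\beta(\Gamma)\asymp\prod_i\max(1,\lambda_i^{-1})$.

\begin{lemma}\label{le:skew1}
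Let $\Gamma\subset\BQ^n$ be a lattice of covolume $1$ on which $Q$ is integer-valued. For $Y\geqslant1$, the number of zeros of $Q$ in $\Gamma$ with $|y|\leqslant Y$ is
$$\ll Y^{n-2+\eps}+Y^{n-3+\eps}\beta(\Gamma),$$
uniformly in $\Gamma$.
\end{lemma}

\begin{proof}
Consider more generally a Euclidean lattice $\Gamma$ of rank $d$ and covolume $O(1)$, carrying a non-degenerate integer-valued form $F$ whose bilinear form satisfies $\langle y,y'\rangle\ll|y||y'|$. Let $Z(\Gamma,Y)$ count its zeros with $|y|\leqslant Y$, including $0$. Clearly $Z(\Gamma,Y)=1$ if $F$ is anisotropic, and $Z(\Gamma,Y)\ll Y\beta(\Gamma)$ if $d=2$.

Let $d\geqslant3$. The Gram determinant of a reduced basis is a non-zero integer, so $\lambda_i\lambda_{\pi(i)}\gg1$ for some permutation $\pi$ and all $i$. As $\prod_i\lambda_i\ll1$, the covolume is $\asymp1$ and $\lambda_d\ll\lambda_1^{-1}$. If $\lambda_1\gg1$, then $F$ has bounded coefficients in this basis, and \eqref{eq:divisor} gives $Z(\Gamma,Y)\ll Y^{d-2+\eps}$.

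Suppose now that $\lambda:=\lambda_1$ is small. A shortest vector $z$ is then a zero of $F$. Give
$$\Gamma':=\{y\in\Gamma:\langle y,z\rangle=0\}/\BZ z$$
the quotient norm and the induced form. The linear form $\langle\cdot,z\rangle$ is integer-valued and has norm $O(\lambda)$. Hence $\Gamma'$ satisfies our hypotheses in rank $d-2$. Lifting short vectors shows that $\beta(\Gamma')\ll\lambda\beta(\Gamma)$. We claim that
\begin{equation}\label{eq:recursion}
Z(\Gamma,Y)\ll Y^{d-2+\eps}+\frac Y\lambda Z(\Gamma',CY).
\end{equation}

The zeros with $\langle y,z\rangle=0$ are covered by the second term. Other zeros exist only if $Y\lambda\gg1$. In that case $\lambda_d\ll Y$, so $\Gamma$ has $O(Y^d)$ points of length $O(Y)$. The reduced basis has bounded products with $z$, so there is $z^*\in\Gamma$ with $|z^*|\ll\lambda^{-1}$ such that $\langle z^*,z\rangle$ generates $\langle\Gamma,z\rangle$. Write
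$$y=az^*+y',\qquad0<|a|\ll Y\lambda,\qquad\langle y',z\rangle=0,\qquad|y'|\ll Y.$$
The equation $F(y)=0$ implies $a\mid F(y')$, and it determines $y$ once $a$ and the class of $y'$ in $\Gamma'$ are known. Each class gives $\gg Y^2$ points of $\Gamma$ of length $O(Y)$, on adding multiples of $z$ and $z^*$. So there are $O(Y^{d-2})$ classes. A class allows $O(Y^\eps)$ values of $a$ if $F(y')\neq0$, and $O(Y\lambda)$ values otherwise. This proves \eqref{eq:recursion}.

By induction, $Z(\Gamma,Y)\ll Y^{d-2+\eps}\beta(\Gamma)$ for all $d\geqslant3$. Applying this to $\Gamma'$ in \eqref{eq:recursion} proves the lemma for $n\geqslant5$. For $n=4$ the form on $\Gamma'$ is anisotropic by \eqref{eq:range}, and the lemma follows again.
\end{proof}

Fix $0<c_0<1$ such that $|\langle y,y'\rangle|<1$ whenever $|y||y'|\leqslant c_0$. If $Q$ is integer-valued on $\Gamma$, the vectors of $\Gamma$ of length at most $c_0$ span a totally isotropic subspace. Put
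$$Z^*(\Gamma,Y):=\#\{y\in\Gamma:|y|\leqslant Y,\ Q(y)=0,\ R(y)\neq0\}.$$

\begin{lemma}\label{le:skew2}
For $\Gamma$ as in Lemma \ref{le:skew1}, $Y\geqslant1$ and $0<t\leqslant c_0$, we have
$$Z^*(\Gamma,Y)\ll Y^{n-2+\eps}\bigl(t^{-1}\lambda_1(\Gamma)^{4-n}+t^{3-n}Z^*(\Gamma,t)\bigr).$$
\end{lemma}

\begin{proof}
Let $k$ be the Witt index of $Q$ over $\BQ$. By \eqref{eq:range} we have $k\leqslant n-3$. Since $\lambda_{k+1}>c_0$ and $\lambda_1\ll1$, we have $\beta(\Gamma)\ll\lambda_1^{4-n}\max(1,\lambda_k^{-1})$. Hence Lemma \ref{le:skew1} suffices if $\lambda_k\geqslant\min(t/4,c_0/Y)$.

Otherwise, independent vectors $z_1,\dots,z_k$ of length at most $\lambda_k$ span a maximal totally isotropic subspace $U$. A zero $y\in\Gamma$ with $|y|\leqslant Y$ is orthogonal to $U$, and so lies in $U$. We may thus assume that $R$ does not vanish identically on $U$. Then $R(v)\neq0$ for some $v$ of the form $z_i$ or $z_i+z_j$. For any $y$, the form $R$ is non-zero at one of $y-v$, $y$, $y+v$. So $\Gamma\cap U$ has at most $3Z^*(\Gamma,t)$ points of length at most $t/2$. It therefore has $O((Y/t)^kZ^*(\Gamma,t))$ points of length at most $Y$.
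\end{proof}

\subsection{Common zeros of $Q$ and $R$}

\begin{lemma}\label{le:V}
The number of primitive $z\in\BZ^n$ with $|z|\leqslant T$ and $Q(z)=R(z)=0$ is $O(T^{n-3})$ if $n\geqslant5$, and $O(T^{1/2})$ if $n=4$.
\end{lemma}

\begin{proof}
If $n=4$, then $V$ is a curve of genus one. The count is at most a power of $\log T$, by the Mordell--Weil theorem and the theory of the canonical height.

Let $n\geqslant5$, and let $U(T)$ count all non-zero common zeros in $\BZ^n$ of length at most $T$. When $n=5$ we omit the $O(T^2)$ zeros that lie on the sixteen lines of $V$. Choose a prime $p\notin S_0$ with $CT<p\ll T$. If two of our zeros $z,z_1$ have the same image in $V(\BF_p)$, then $z_1=az+pv$ with $p\nmid a$, and
$$-a\langle z,z_1\rangle=Q(z_1-az)=p^2Q(v).$$
As $p>CT$, this forces $\langle z,z_1\rangle=0$. The same holds for the bilinear form of $R$. Thus the zeros in one class span a vector space contained in the cone over $V$. Its dimension is at most $\lfloor(n-1)/2\rfloor$ because $V$ is smooth, and is at most $1$ when $n=5$. In all cases it is at most $n-4$.

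Let $0<\eta<1$. In the lattice generated by the zeros in one class, the number of points of length at most $T$ is at most $(C/\eta)^{n-4}$ times the number of points of length at most $\eta T$. The non-zero points among the latter belong to the same class. Summing over the classes, we obtain
$$U(T)\leqslant(C/\eta)^{n-4}\bigl(U(\eta T)+O(T^{n-3})\bigr).$$
Fix $\eta$ with $C^{n-4}\eta\leqslant\frac12$ and iterate to get $U(T)\ll T^{n-3}$.
\end{proof}

\section{Counting points on $X$}\label{se:counting}

Fix a finite set of primes $S\supset S_0$, and put $\BZ_S=\prod_{p\in S}\BZ_p$ and $\nu_S=\prod_{p\in S}\nu_p$. Fix a locally constant function $\phi$ on $\BZ_S^n$ that is invariant under $\BZ_S^\times$, and fix $w\in C_c^\infty(\BR^n)$. We assume that $v_p(R)$ is bounded on the support of $\phi$ for each $p\in S$, and that $R\neq0$ on the support of $w$. Set
$$\fc:=\nu_\infty(w)\nu_S(\phi)\prod_{p\notin S}\nu_p^*.$$
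The symbol $\sum^\flat$ denotes a sum over the $x\in\BZ^n$ with $Q(x)=0$ that are divisible by no prime outside $S$. The modulus $q$ is always free of primes from $S$.

Most of this section is concerned with the following mean value.

\begin{theorem}\label{thm:r}
Suppose that, for each $v\in S\cup\{\infty\}$, the values of $R$ on the supports of $\phi$ and $w$ are norms from $K\otimes\BQ_v$. Then
$$\sideset{}{^\flat}\sum_x\phi(x)w(x/B)\,r(R(x)')=2\fc B^{n-2}\prod_{p\notin S}\sum_{j\geqslant0}\chi(p)^j\rho(p^j)+o(B^{n-2}).$$
\end{theorem}

Its main input is a level of distribution for
$$A_q:=\sideset{}{^\flat}\sum_{x:\ q\mid R(x)}\phi(x)w(x/B).$$

\begin{proposition}\label{prop:level}
There is $\delta_1>0$ such that, for $\frac12\leqslant D\leqslant B$,
$$\sum_{q\sim D}\bigl|A_q-\rho(q)\fc B^{n-2}\bigr|\ll B^{n-2}\left(\frac DB\right)^{\delta_1}(\log B)^\eps.$$
\end{proposition}

\subsection{Neighbouring lattices}

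Let $\xi\in V(\BZ/q\BZ)$. By Hensel's lemma we may represent $\xi$ by an integer vector with $q^2\mid Q(\xi)$. Define
$$\Lambda_\xi:=\{x\in\BZ\xi+q\BZ^n:\langle x,\xi\rangle\equiv0\bmod q^2\},\qquad\Gamma_\xi:=q^{-1}\Lambda_\xi.$$
The lattice $\Lambda_\xi$ has index $q^n$ in $\BZ^n$. The identity
$$Q(a\xi+qz)=a^2Q(\xi)+aq\langle\xi,z\rangle+q^2Q(z)$$
has two consequences. First, $Q$ is integer-valued on $\Gamma_\xi$, a lattice of covolume $1$. Second, a zero $x$ of $Q$ that is primitive modulo $q$ lies in $\Lambda_\xi$ exactly when it reduces to $\xi$. Hence such a zero lies in exactly one $\Lambda_\xi$ if $q\mid R(x)$, and in none otherwise.

We write $\sum_{q,\xi}$ for a sum over $q\sim D$ and $\xi\in V(\BZ/q\BZ)$. By \eqref{eq:classes} it has $O(D^{n-2})$ terms. Let $g(z)$ be the greatest common divisor of the coordinates of $z$.

\begin{lemma}\label{le:incidence}
Let $z$ run over the non-zero zeros of $Q$ in $\Lambda_\xi$ with $|z|\leqslant T$. Then
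$$\sum_{q,\xi}\ \sum_{z:\ R(z)\neq0}g(z)^{1/4}\ll T^{n-2}(\log(2+T))^\eps,\qquad\sum_{q,\xi}\ \sum_{z:\ R(z)=0}1\ll DT^{n-3}.$$
\end{lemma}

\begin{proof}
Write $z=g(z)z_0$, and put $h=(g(z),q)$, $q=dh$ and $g(z)=eh$. Since $z\in\BZ\xi+q\BZ^n$, the vectors $z_0$ and $\xi$ define the same projective point modulo $d$. In particular $d\mid R(z_0)$. If $p\,\|\,h$ and $p\nmid de$, the second condition defining $\Lambda_\xi$ gives $p\mid\langle z_0,\xi\rangle$. This puts $\xi\bmod p$ on a hyperplane section of $V$, which has $O(p^{n-4})$ points. So for given $z_0,d,e,h$ there are at most $h^{n-3}\gamma(h)$ choices of $\xi$, where
$$\gamma(h):=C^{\omega(h)}\prod_{p\|h,\ p\nmid de}p^{-1}.$$
An Euler product shows that $\sum_h\gamma(h)h^{-5/8}\ll\theta(de)^C$. Therefore
$$\sum_{h\sim H}h^{n-3+1/4}\gamma(h)\ll H^{n-2-1/8}\theta(de)^C.$$
When $h\sim H$ we have $d\asymp D/H$ and $|z_0|\leqslant T/(He)$.

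If $R(z_0)\neq0$, the sum of $\theta(d)^C$ over the possible $d$ is $\ll\Delta(R(z_0))\theta(R(z_0))^C$. By \eqref{eq:DeltaZ}, the first sum in the lemma is
$$\ll(\log(2+T))^\eps\sum_H\sum_eH^{n-2-1/8}e^{1/4}\theta(e)^C\left(\frac T{He}\right)^{n-2},$$
where $H$ runs over powers of $2$. This is the required bound, as $n\geqslant4$.

If $R(z_0)=0$, the sum over $d$ is $O(D/H)$. By Lemma \ref{le:V}, the sum of $\theta(e)^C$ over $e$ and $z_0$ is $O((T/H)^{n-3})$. The second sum is thus $\ll DT^{n-3}\sum_HH^{-1/8}$.
\end{proof}

\begin{lemma}\label{le:cusp}
For $0<\eta\leqslant c_0^2$ and $Y\geqslant1$, we have
\begin{align}
\sum_{q,\xi:\ \lambda_1(\Gamma_\xi)\leqslant\eta}1&\ll\eta^{n-3}D^{n-2}(\log(2+D))^\eps,\label{eq:cusp1}\\
\sum_{q,\xi:\ \lambda_1(\Gamma_\xi)\leqslant\eta}Z^*(\Gamma_\xi,Y)&\ll\eta^{1/2}Y^{n-2+\eps}D^{n-2}(\log(2+D))^\eps.\label{eq:cusp2}
\end{align}
\end{lemma}

\begin{proof}
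A vector of $\Gamma_\xi$ of length at most $c_0$ is a zero of $Q$. So \eqref{eq:cusp1} follows from Lemma \ref{le:incidence} with $T=2\eta D$.

For \eqref{eq:cusp2}, apply Lemma \ref{le:skew2} with $t=\eta^{1/2}$. By \eqref{eq:cusp1} and a dyadic decomposition, the sum of $\lambda_1(\Gamma_\xi)^{4-n}$ over the pairs in question is $\ll\eta D^{n-2}(\log(2+D))^\eps$. By Lemma \ref{le:incidence}, the sum of $Z^*(\Gamma_\xi,t)$ is $\ll(tD)^{n-2}(\log(2+D))^\eps$. These two bounds give \eqref{eq:cusp2}.
\end{proof}

\begin{remark}
A rational point of $V$ produces a very skew neighbour for every $q$. When $n=4$, or when $n=5$ and $V$ contains a rational line, such neighbours carry a positive proportion of all short vectors. This is why Lemma \ref{le:skew2} counts only the zeros with $R\neq0$.
\end{remark}

\subsection{Contribution of the small divisors}

\begin{proof}[Proof of Proposition \ref{prop:level}]
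Put $Y=B/D$, $E=Y^\kappa$ and $\eta=c_0^2Y^{-\kappa}$, where $\kappa>0$ is small. We have $A_q=\sum_\xi A_\xi$, where $A_\xi$ is the part of the sum with $x\in\Lambda_\xi$. By \eqref{eq:rho} it suffices to bound
$$\sum_{q,\xi}\bigl|A_\xi-\fc_qB^{n-2}\bigr|,\qquad\fc_q:=\frac{\fc}{\#\CQ(\BZ/q\BZ)}\ll q^{2-n}.$$
By Lemma \ref{le:cusp}, the pairs with $\lambda_1(\Gamma_\xi)\leqslant\eta$ contribute $O(B^{n-2}Y^{-\kappa/2+\eps}(\log B)^\eps)$.

For the other pairs, write
$$A_\xi=\sum_e\mu(e)A_\xi(e),\qquad A_\xi(e):=\sum_{\substack{x\in\Lambda_\xi\cap e\BZ^n\\Q(x)=0}}\phi(x)w(x/B),$$
where $e$ is squarefree and free of primes from $S$. A given $x$ occurs for $O(E^{-1/8}g(x)^{1/4})$ values of $e>E$. By Lemma \ref{le:incidence}, these $e$ contribute $O(E^{-1/8}B^{n-2}(\log B)^\eps)$ in total.

Let $e\leqslant E$. Express $\phi$ as a fixed linear combination of indicator functions of lattices, and divide $x$ by $q$. We obtain sublattices of $\Gamma_\xi$ of index $O(e^n)$. Proposition \ref{prop:uniform} gives
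$$A_\xi(e)=\fc_\xi(e)B^{n-2}+O\bigl((E/\eta)^CY^{n-2-\delta}\bigr),$$
where
$$\fc_\xi(e):=\nu_\infty(w)\nu_S(\phi)\prod_{p\notin S}\nu_p\bigl((\Lambda_\xi\cap e\BZ^n)\otimes\BZ_p\bigr).$$
Summed over $e,q,\xi$, these errors are $O(B^{n-2}Y^{-\delta/2})$ if $\kappa$ is small enough.

It remains to sum the main terms. All points of $\CQ(\BZ/p^j\BZ)$ carry the same measure of primitive zeros, so $\sum_e\mu(e)\fc_\xi(e)=\fc_q$. Suppose that $p\mid q$. Then $\Gamma_\xi\otimes\BZ_p$ is unimodular, whence $\nu_p(\Lambda_\xi\otimes\BZ_p)=|q|_p^{n-2}(1+O(p^{-1}))$. The primitive vectors of $\BZ_p^n$ in this lattice also have measure $|q|_p^{n-2}(1+O(p^{-1}))$. So the condition $p\mid x$ has relative measure $O(p^{-1})$. If $p\nmid q$, it has relative measure $p^{2-n}$. By Rankin's trick,
$$\sum_{e>E}|\fc_\xi(e)|\ll E^{-1/2}q^{2-n}\theta(q)^C.$$
By \eqref{eq:classes}, the sum of this bound over $q$ and $\xi$ is $O(E^{-1/2})$. This completes the proof.
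\end{proof}

\subsection{The middle divisors and the proof of Theorem \ref{thm:r}}

Put
$$L:=(\log B)^{1/(500n^2)}.$$
Let $x$ be counted in Theorem \ref{thm:r} with non-zero weight, and put $a=R(x)'$. Then $a\asymp B^2$, and $x$ is a bounded multiple of an element of $\CZ$. Hilbert reciprocity and the hypothesis on local norms give $\chi(a)=1$. Pairing $q$ with $a/q$, we obtain for large $B$
\begin{equation}\label{eq:three}
r(a)=2\sum_{\substack{q\mid a\\q\leqslant B/L}}\chi(q)+\sum_{\substack{q\mid a\\B/L<q<aL/B}}\chi(q).
\end{equation}
By Proposition \ref{prop:level}, the first sum contributes
$$2\fc B^{n-2}\sum_{q\leqslant B/L}\chi(q)\rho(q)+O\bigl(B^{n-2}L^{-\delta_1}(\log B)^\eps\bigr).$$
By \eqref{eq:rho}, the function $\chi\rho$ is the convolution of $\chi(q)/q$ with an absolutely summable function. So this expression equals the main term of Theorem \ref{thm:r} up to $o(B^{n-2})$.

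The second sum in \eqref{eq:three} is $O(\Delta(a,\chi)\log L)$. It is empty unless $a=q_1q_2$ with $B/L<q_1,q_2\ll BL$. Let $\mathcal X$ be the set of $x$ for which such a factorisation exists. We shall show that
\begin{equation}\label{eq:X}
\#\mathcal X\ll B^{n-2}L^{-1}\log L.
\end{equation}
By Cauchy's inequality and \eqref{eq:DeltaZ}, the second sum in \eqref{eq:three} then contributes $O(B^{n-2}L^{-1/2}(\log B)^\eps)$, and Theorem \ref{thm:r} follows.

Put $\omega_2(a):=\sum_p\min(v_p(a),2)$. Apply \eqref{eq:mult} to $F=(3/2)^{\omega_2}$, with $\gamma=\frac32$. Since $\frac32\log\frac32-\frac12>\frac1{10}$, there are only $O(B^{n-2}(\log B)^{-1/10})$ vectors $x$ with $\omega_2(a)>\frac32\log\log B$.

We always have $\omega(q_1)+\omega(q_2)\leqslant\omega_2(a)$. So for each remaining $x\in\mathcal X$, one of $q_1,q_2$ lies in the set
$$\mathcal E:=\{q:\omega(q)\leqslant\tfrac34\log\log B\}.$$
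Let $B/L\ll D\ll BL$. The standard upper bound for sums of multiplicative functions gives
$$\sum_{q\sim D,\ q\in\mathcal E}\theta(q)^C\leqslant(\log B)^{\frac34\log\frac43}\sum_{q\sim D}(\tfrac34)^{\omega(q)}\theta(q)^C\ll D(\log B)^{-1/30}.$$
The number of our $x$ for which $a$ has a divisor $q\sim D$ in $\mathcal E$ is at most $\sum_{q,\xi:\ q\in\mathcal E}Z^*(\Gamma_\xi,CL)$. Take $\eta=L^{-8n}$. For the lattices with $\lambda_1\leqslant\eta$ we use \eqref{eq:cusp2}. For the others we use \eqref{eq:classes} and the trivial bound $Z^*\ll(L/\eta)^n$. The result is
$$\ll B^{n-2}L^{2n}\bigl(\eta^{1/2}(\log B)^\eps+\eta^{-n}(\log B)^{-1/30}\bigr)\ll B^{n-2}L^{-1}.$$
There are $O(\log L)$ dyadic values of $D$, so \eqref{eq:X} holds.\qed

\subsection{Contribution of the Hecke characters}

We now pass from ideals to elements of $K$. Let $K_S:=(K\otimes\BR)\times\prod_{p\in S}(K\otimes\BQ_p)$. Let $\mathcal F$ be a bounded equicontinuous family of functions on $K_S^\times$, all supported in one compact set. For $f\in\mathcal F$ and a non-zero integer $\ell$, put
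$$r_f(\ell):=\sum_{\substack{\alpha\in\CO_K[1/S]\\\Nm(\alpha)=\ell}}f(\alpha/B,\alpha).$$
Let $I_f(\ell)$ be the integral of $f$ against the Leray measure on the set where the norm is $\ell/B^2$ at infinity and $\ell$ at each $p\in S$. Put $L^S:=\prod_{p\notin S}(1-\chi(p)/p)^{-1}$.

\begin{lemma}\label{le:Hecke}
As $B\to\infty$,
$$\sideset{}{^\flat}\sum_{x:\ \phi(x)w(x/B)\neq0}\ \sup_{f\in\mathcal F}\left|r_f(R(x))-\frac{I_f(R(x))}{2L^S}\,r(R(x)')\right|=o(B^{n-2}).$$
\end{lemma}

\begin{proof}
By splitting $f$ into finitely many pieces, we may assume that the norm has a fixed sign, and fixed valuations at $S$, on the common support. We may also assume that $\ell=R(x)$ has this sign and these valuations, since otherwise both terms vanish.

Let $U$ be the product of the local unit groups of $K$ outside $S$. Put $\Phi=f\otimes1_U$ and
$$\widetilde f(z):=\sum_{\gamma\in K^\times}\Phi(\gamma z)\qquad(z\in\BA_K^\times).$$
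For an integral ideal $\fa$ prime to $S$, let $z_\fa$ be an idele which is $1/B$ at infinity, is $1$ at $S$, and generates $\fa^{-1}$ elsewhere. Then
$$r_f(\ell)=\sum_{\Nm\fa=\ell'}\widetilde f(z_\fa).$$

Let $\mathbf T$ be the norm-one torus of $K$. We first compute the mean of $\widetilde f(tz_\fa)$ over $t$ in the compact group $\mathbf T(\BQ)\backslash\mathbf T(\BA)$, where $\Nm\fa=\ell'$. If $\Phi(\gamma tz_\fa)\neq0$, then $\Nm(\gamma)=\ell$, as one sees by comparing signs and valuations. The product of the Leray measures is the Tamagawa measure of $\mathbf T$, and it gives our compact group volume $2$ \cite{Ono}. Moreover $\mathbf T(\BZ_p)$ has measure $1-\chi(p)/p$ for $p\notin S$. If $\ell$ is a norm from $K$, unfolding the sum over $\gamma$ therefore shows that the mean is $I_f(\ell)/(2L^S)$. If it is not, the mean is $0$. In that case $I_f(\ell)=0$ by the Hasse norm theorem, because $\ell$ is a local norm outside $S\cup\{\infty\}$. So the mean is $I_f(\ell)/(2L^S)$ in all cases.

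The group $\BA_K^\times/K^\times U$ is the product of $\BR_{>0}$ and a compact group. Fix $\eta>0$. The functions $\widetilde f$ form a precompact family. By the Stone--Weierstrass theorem, each is uniformly within $\eta$ of a sum $\sum_\psi h_\psi(|z|)\psi(z)$, where $\psi$ runs over a fixed finite set of characters of the compact factor and $h_\psi\ll_\eta1$. Averaging over $\mathbf T$ removes exactly the $\psi$ that are non-trivial on $\mathbf T(\BA)$. The supremum in the lemma is therefore at most
\begin{equation}\label{eq:approx}
2\eta\,r(\ell')+O_\eta\Bigl(\sum_\psi|\lambda_\psi(\ell')|\Bigr),\qquad\lambda_\psi(a):=\sum_{\Nm\fa=a}\psi(z_\fa),
\end{equation}
where only these $\psi$ occur. The function $\lambda_\psi$ is multiplicative and independent of $B$, and $|\lambda_\psi|\leqslant r$.

By Hilbert's Theorem 90, $\psi_1(z):=\psi(z/\bar z)$ is a non-trivial Hecke character. It is trivial on $\BR_{>0}$, so Hecke's prime ideal theorem gives $\sum_{\Nm\fp\leqslant T}\psi_1(z_\fp)/\Nm\fp\ll1$. For inert $p$ we have $\lambda_\psi(p)=0$. For split $p=\fp\bar\fp$ we have
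$$|\lambda_\psi(p)|=|1+\psi_1(z_\fp)|\leqslant\tfrac32+\tfrac12\operatorname{Re}\psi_1(z_\fp).$$
Thus \eqref{eq:mult} applies to $F(a)=|\lambda_\psi(a')|$ with $\gamma=\frac34$, and to $F(a)=r(a')$ with $\gamma=1$. The sum of \eqref{eq:approx} over $x$ is
$$O(\eta B^{n-2})+O_\eta\bigl(B^{n-2}(\log B)^{-1/4}\bigr).$$
Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Deduction of the main theorems}\label{se:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work with the system \eqref{eq:normal}. The solutions with $R(x)=0$ have $\alpha=0$, and contribute $O(B^{n-3})$ by Lemma \ref{le:V}. If $R(x)\neq0$, the number of $\alpha\in\CO_K$ of size $O(B)$ with $\Nm(\alpha)=R(x)$ is
$$\ll r(R(x))\,\mathcal L(x),\qquad\mathcal L(x):=\log\left(2+\frac{B^2}{|R(x)|}\right).$$

We claim that, uniformly in $g\in\BN$ and in the prime $p$,
\begin{equation}\label{eq:tight}
\sum_{x\in g\CZ,\ |x|\ll B}r(R(x))\bigl(1+v_p(R(x))\bigr)\mathcal L(x)^2\ll\tau(g^2)^2\left(\frac Bg\right)^{n-2}.
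\end{equation}
The multiplicative function $F(a)=r(a)(1+v_p(a))$ satisfies $F(g^2a)\leqslant\tau(g^2)^2F(a)$. Apply Proposition \ref{prop:sieve} to it with dyadic values of $s\geqslant T^{-\kappa}$. Here $\Sigma\ll\log T$, so
$$\sum_{x_0\in\CZ,\ T/2\leqslant|x_0|\leqslant T}F(R(x_0))\log^2\left(2+\frac{T^2}{|R(x_0)|}\right)\ll T^{n-2}.$$
Multiplying by $\log^2(2+B/gT)$ and summing over dyadic $T\ll B/g$ gives \eqref{eq:tight}.

Let $P$ and $k$ be large, let $s>0$ be small, and let $S$ be the set of primes up to $P$. Consider the solutions for which $x$ is divisible by a prime greater than $P$, or $v_p(R(x))>k$ for some $p\in S$, or $0<|R(x)|\leqslant2sB^2$. By \eqref{eq:tight}, they contribute $O(\mathcal RB^{n-2})$ to $N_W(B)$, where
$$\mathcal R:=P^{-1/2}+\frac Pk+\frac1{\log(1/s)}$$
and the implied constant is independent of $P,k,s$.

Put $W_s(\alpha,y):=W(\alpha,y)\varpi(\Nm(\alpha)/s)$. Let $\Psi_k$ be the indicator function of the set of $(\alpha,x)\in\CM\otimes\BZ_S$ with $v_p(\Nm(\alpha))\leqslant k$ for all $p\in S$. We have shown that
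$$N_W(B)=\sideset{}{^\flat}\sum_{x:\ R(x)\neq0}r_{f_x}(R(x))+O(\mathcal RB^{n-2}+B^{n-3}),\qquad f_x:=W_s(\cdot\,,x/B)\otimes\Psi_k(\cdot\,,x).$$
The functions $f_x$ lie in a family $\mathcal F$ of the kind considered above. Only those $x$ occur for which $|x|\ll B$, $|R(x)|\geqslant sB^2$ and $v_p(R(x))\leqslant k$ for $p\in S$. Apply Lemma \ref{le:Hecke} with any pair of weights that are non-zero on this range. The sum above becomes
$$\frac1{2L^S}\sideset{}{^\flat}\sum_x\phi(x)w(x/B)\,r(R(x)')+o(B^{n-2}),$$
where now $\phi$ and $w$ are the Leray integrals
$$\phi(x):=\int_{\Nm(\alpha)=R(x)}\Psi_k(\alpha,x),\qquad w(y):=\int_{\Nm(\alpha)=R(y)}W_s(\alpha,y).$$
These functions satisfy all the hypotheses of Theorem \ref{thm:r}. In particular $\phi$ is invariant under $\BZ_S^\times$, because $\CM$ is a lattice and the Leray measures of the conics are preserved by scaling $\alpha$. Moreover $\nu_\infty(w)=\sigma_\infty(W_s)$ and $\nu_S(\phi)=\sigma_S(\Psi_k)$, where $\sigma_S=\prod_{p\in S}\sigma_p$. Theorem \ref{thm:r} and \eqref{eq:sigmastar} give
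$$\limsup_{B\to\infty}\Bigl|\frac{N_W(B)}{B^{n-2}}-\sigma_\infty(W_s)\sigma_S(\Psi_k)\prod_{p>P}\sigma_p^*\Bigr|\ll\mathcal R.$$
Let $s\to0$ and $k\to\infty$, and then let $P\to\infty$. The locus $\Nm(\alpha)=0$ has measure zero at every place, and $\prod_{p>P}\sigma_p^*\to1$. Hence $N_W(B)/B^{n-2}\to\mathfrak S\,\mathfrak J(W)$. Since $n-2=m-4$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manin}]
The measure $\sigma_\infty$ is homogeneous, so the set $\|\bx\|=1$ has measure zero. By approximation from above and below, Theorem \ref{thm:main} also holds when $W$ is the indicator function of the unit ball. The number of non-zero solutions with $\|\bx\|\leqslant B$ is $O(B^{m-4})$ for all $B>0$, and $m-4\geqslant2$. M\"obius inversion and dominated convergence therefore show that restricting to primitive $\bx$ divides the leading constant by $\zeta(m-4)$. Each rational point has two primitive representatives.
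\end{proof}

\end{document}
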